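\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Critical Landau damping]{Critical Landau damping\\ for the Vlasov--Poisson and Vlasov-HMF equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the threshold at which Landau damping stops, for Vlasov equations on the circle that include the Vlasov--Poisson system and the HMF model. Near a marginally stable homogeneous state, we construct an open set of analytic data divided in two by a Lipschitz hypersurface. On one side, the field decays exponentially. On the hypersurface, it decays exactly like $t^{-\alpha}$, where $\alpha=3.2316\ldots$ depends neither on the interaction nor on the state. On the other side, at a small distance $\Delta$, the damping is arrested at a time of order $\Delta^{-1}$ and an amplitude of order $\Delta^{\alpha}$, and the field grows again.
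\end{abstract}

\subjclass{35Q83, 35B40}
\keywords{Vlasov equations, Landau damping, critical exponents, HMF model}
\maketitle

\section{Introduction}

This paper is about the limit of validity of Landau damping. A plasma wave of small amplitude is damped, whereas a larger one is expected to trap particles and survive \cite{ON}. Simulations and formal theories indicate that a sharp threshold separates the two regimes \cite{SK,LD,BCP}. Ivanov, Cairns and Robinson \cite{ICR,IC} found numerically that this threshold behaves like a critical point. At a distance $\Delta$ above it, the damping stops at a time $\Delta^{-0.90}$ and an amplitude $\Delta^{2.7}$, before any trapping is visible.

We prove that such a transition exists and compute its exponents. In particular, we obtain positive analytic solutions that converge weakly to a homogeneous state with a field decaying like a power of time.

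The mathematical theory has so far dealt with the two regimes separately. Mouhot and Villani \cite{MV} proved exponential damping for small analytic perturbations of a state satisfying the Penrose criterion, and Gevrey data are treated in \cite{BMM,GNR,IPWW}. For the HMF model, Faou and Rousset \cite{FR} showed that Sobolev regularity is enough and gives a polynomial rate. For Vlasov--Poisson at low regularity, there are undamped waves \cite{LZ} and cascades of echoes \cite{B,Luo}. In these works, slow decay is due to the roughness of the data. Algebraic damping of nonlinear origin was proposed heuristically by Isichenko \cite{I}, with a different exponent, but the analytic solutions constructed afterwards \cite{CM,HV} are all exponentially damped. To our knowledge, there was no algebraically damped analytic solution on the torus, and no rigorous description of the threshold.

\subsection{The Vlasov equation}
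For $(x,v)\in\T\times\R$, we consider
$$\partial_tf+v\partial_xf=\partial_x\phi\,\partial_vf,\qquad \phi=\sum_{k\ne0}W_k\zeta_k(t)e^{ikx},$$
where the $\zeta_k$ are the Fourier coefficients of $\int f\dd v$. We assume that $W_k=W_{-k}\in\R$, $W_1\neq0$ and $|W_k|\le Ck^{-2}$. This covers Vlasov--Poisson with either sign, and the HMF model, for which $W_k=0$ when $|k|\ge2$.

As in \cite{FR}, we use the profile $g(t,x,v)=f(t,x+tv,v)$ and its Fourier transform $\hat g_k(\xi)=\frac1{2\pi}\iint ge^{-ikx-i\xi v}\dd x\dd v$. The equation becomes
\begin{equation}\label{vlasov}
\partial_t\hat g_k(t,\xi)=-\sum_{l\ne0}lW_l\,\zeta_l(t)\,(\xi-kt)\,\hat g_{k-l}(t,\xi-lt),\qquad \zeta_k(t)=\hat g_k(t,kt).
\end{equation}
All our solutions are analytic, hence unique by the Cauchy--Kovalevskaya theorem. The equation for $f$ is autonomous, so we may prescribe the data at any time $t_0$.

\subsection{The marginal case of the Penrose criterion}
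Let $\eta(v)\ge0$ be an integrable homogeneous state with $|\hat\eta(\xi)|\le Ce^{-4c_0|\xi|}$ for some $c_0>0$. For $k\geq1$, set
$$K_k(t)=k^2W_k\,t\,\hat\eta(kt),\qquad D_k(z)=1+\int_0^\infty K_k(t)e^{-zt}\dd t.$$
The Penrose criterion asks that no $D_k$ vanish in $\re z\ge0$. We assume that it fails in the simplest way.

\medskip
\noindent{\bf (H)} \emph{The only zero of the $D_k$, $k\ge1$, in $\re z\ge0$ is a simple zero $z=-iv_0$ of $D_1$, with $v_0\in\R$ and $\eta(v_0)>0$.}
\medskip

Examples follow from Penrose's winding argument, since a zero $z=-ikv$ of $D_k$ with $v\in\R$ requires $\eta'(v)=0$. Let $M$ be the standard Gaussian. In the gravitational and attractive HMF cases with $W_1=-1$, one can take $\eta=M$. For a plasma, take $v_0$ large and
$$\eta=M+v_0M(v_0)(v-v_0)e^{-(v-v_0)^2},\qquad \frac1{k^2W_k}=\int\frac{\eta'(v)}{v-v_0}\dd v\sim v_0^{-2}.$$
The only local minimum of $\eta$ is then $v_0$. This describes a plasma exponentially close to the Maxwellian, in a box of about $2\pi v_0$ Debye lengths.

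\subsection{Main result}
Define $\alpha=3+\beta$, where $\beta\in(0,1)$ solves
\begin{equation}\label{beta}
\int_0^1\frac{(1+y)^{2+2\beta}-1}{y^{1+\beta}}\dd y=\frac1\beta .
\end{equation}
The left side increases with $\beta$, so the root is unique. Bounding $(1+y)^{2+2\beta}$ by its Taylor polynomials of degrees two and three gives $0.22<\beta<0.24$, which is all we use. Numerically, $\beta=0.2316\ldots$

Let $\mathcal A$ be the Banach space of real functions $h$ with $\hat h$ continuous and
$$\|h\|=\sup_{k,\xi}e^{10|k|+c_0|\xi|}|\hat h_k(\xi)|<\infty.$$

\begin{theorem}\label{main}
Assume {\bf (H)} and let $0<\delta_0<1/3$. There are $\theta>0$, times $0<t_0<T$, an open set $\Uc\subset\mathcal A$ and a Lipschitz map $\lambda:\Uc\to\C$ with the following properties, in which the implicit constants are uniform on $\Uc$.

{\rm (i)} The set $\Sigma=\{\re\lambda=0\}$ is a Lipschitz hypersurface across which $\re\lambda$ changes sign, and $|\re\lambda(h)|\asymp\operatorname{dist}(h,\Sigma)$. It is crossed by a curve of data satisfying $|h-\eta|\le3\delta_0\eta$. The $x$-average of every $h\in\Uc$ satisfies the Penrose criterion.

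{\rm (ii)} For $h\in\Uc$, let $t_*=\infty$ if $\re\lambda\le0$. Otherwise, let $t_*>0$ solve $e^{t_*\re\lambda}=(1+t_*/T)^{1/20}$. There is $Z\in\C$, $|Z|\asymp1$, such that the solution of \eqref{vlasov} with $g(t_0)=h$ satisfies, for $T\le t<t_*$,
\begin{equation}\label{law}
\Big|\frac{\zeta_1(t)}{Z\,t^{-\alpha}e^{\lambda t}}-1\Big|\le\frac1{10}\Big(\frac Tt\Big)^\theta,\qquad \sum_{k\ge2}|\zeta_k(t)|\lesssim\frac{|\zeta_1(t)|}{t}.
\end{equation}
\end{theorem}

The three regimes are read off from \eqref{law}.

\begin{corollary}\label{cor}
Let $h\in\Uc$ and $\Delta=\operatorname{dist}(h,\Sigma)$.

{\rm (a)} If $\re\lambda<0$, the field decays exponentially, at a rate $\asymp\Delta$.

{\rm (b)} If $h\in\Sigma$, then $t^\alpha\|\partial_x\phi(t)\|_{L^\infty}$ has a finite positive limit. Moreover, $f(t)$ converges weakly to a homogeneous state $\eta^\infty$ whose function $D_1$ vanishes at $\lambda\in i\R$.

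{\rm (c)} If $\re\lambda>0$ and $\Delta$ is small, the minimum of $|\zeta_1|$ on $[T,t_*]$ is $\asymp\Delta^\alpha$, and it is reached only at times $\asymp\Delta^{-1}$. By time $t_*$, the field has grown again by a factor at least $\Delta^{-1/21}$.
\end{corollary}

In case (c), $t^2|\zeta_1(t)|\asymp\Delta^{1+\beta}$ at the time of arrest. The arrest therefore occurs long before one bounce period has elapsed, as observed in \cite{IC}. Our exponents $1$ and $\alpha$ are somewhat larger than the fitted values quoted above.

The result has two limitations. The set $\Uc$ is constructed, and we do not prove that the family $(1+A\cos x)M(v)$ used in the simulations has the same behaviour. Also, nothing is claimed after time $t_*$.

Here is the mechanism. The field at time $s$ acts on the mode $k=-1$ of the profile, and leaves in the spatial average a ripple of frequency $s$ and size $s\zeta_1(s)$. This ripple modifies the dispersion relation at later times, through the resonant term singled out in \cite{FR}. After rescaling, the leading equation is
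\begin{equation}\label{model}
\eps b'(\tau)+d\,b(\tau)=\int_0^{\tau/2}\xi^2\,b(\xi)\,b(\tau-\xi)\dd\xi .
\end{equation}
At the threshold, $d=\int_0^\infty\xi^2b$ and the derivative is negligible. The remaining equation is homogeneous in $b$, and it is solved by $\tau^{-\alpha}$ exactly when \eqref{beta} holds. Nonlocal amplitude equations of a similar kind, with cubic nonlinearities, are familiar in the formal theory of critical layers \cite{H,BBP}.

Section \ref{secamp} studies \eqref{model}. Section \ref{secapriori} reduces \eqref{vlasov} to \eqref{model} for all times. Since the critical field decays only polynomially, the echoes cannot be controlled by a Gevrey norm as in \cite{BMM,GNR}. We combine the decreasing radius of analyticity used there with a rate of decay whose exponent grows linearly with $k$. The theorem and its corollary are proved in Sections \ref{secthm} and \ref{seccor}.

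\section{The amplitude equation}\label{secamp}

The constants in this section do not depend on the small parameter $\eps>0$.

\subsection{The self-similar solution}
For functions on $(0,\infty)$, set
\begin{align*}
Q(f_1,f_2)(\tau)&=\int_0^{\tau/2}\xi^2f_1(\xi)f_2(\tau-\xi)\dd\xi,\\
\tilde Q(f_1,f_2)(\tau)&=\int_0^{\tau/2}\xi^2f_1(\xi)\big(f_2(\tau-\xi)-f_2(\tau)\big)\dd\xi-f_2(\tau)\int_{\tau/2}^\infty\xi^2f_1(\xi)\dd\xi .
\end{align*}
Thus $\tilde Q=Q-f_2\int_0^\infty\xi^2f_1$ whenever the last integral converges. Let $b_0=\tau^{-\alpha}$ and $w(x)=x^{-1-\beta}(1-x)^{-\alpha}$. By the substitution $x=y/(1+y)$, condition \eqref{beta} says that
\begin{equation}\label{fp}
\mathrm{f.p.}\!\int_0^{1/2}w(x)\dd x=0,\qquad\text{that is,}\qquad\tilde Q(b_0,b_0)=0,
\end{equation}
where f.p.\ is Hadamard's finite part at $0$.

Let $\tau_0=\eps^3$. Fix a smooth function $0\le b_*\le b_0$ that vanishes for $\tau\le2\tau_0$ and equals $b_0$ for $\tau\ge3\tau_0$, and put $d_*=\int_0^\infty\xi^2b_*$. We define $\sigma$ as the product of
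$$\eps b_*'+d_*b_*-Q(b_*,b_*)$$
with a smooth cutoff equal to $1$ on $(0,1]$ and to $0$ on $[3/2,\infty)$. It is smooth and supported in $[2\tau_0,3/2]$. For $\tau\ge1$ we have $Q(b_*,b_*)-d_*b_*=\tilde Q(b_*-b_0,b_0)=O(\tau_0^{1-\beta})$, so that $|\sigma|\lesssim\eps$ there.

\subsection{The linearized equation}
Relative perturbations of $b_0$ are governed by
$$\Lc_\eps\varphi(\tau)=\eps\tau^\beta\varphi'(\tau)+\int_0^{1/2}w(x)\big(\varphi(\tau)-\varphi(x\tau)-\varphi((1-x)\tau)\big)\dd x,\qquad\tau\ge1.$$
Let $\theta\in(0,1/100]$ be given by Lemma \ref{symbol} below. We denote by $\Yc$ the space of functions $F=f+D\tau^\beta$ on $[1,\infty)$, with $D\in\C$, normed by $\sup\tau^\theta|f|+|D|$. We denote by $\Xc$ the space of locally Lipschitz functions on $(0,\infty)$ that vanish on $(0,1]$ and can be written $\varphi=a+q\tau+\delta$, with $a,q\in\C$ and
$$\|\varphi\|_\Xc=|a|+|q|+\sup_{\tau\ge1}\tau^\theta\Big(|\delta|+\eps\tau^\beta|\delta'|+\sup_{0<x\le1/2}\frac{|\delta(\tau)-\delta((1-x)\tau)|}{x^\beta}\Big)<\infty.$$

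\begin{proposition}\label{linear}
For small $\eps$, the operator $\Lc_\eps$ has a linear right inverse $\mathcal S:\Yc\to\Xc$ whose norm is bounded by a constant $C_0$ independent of $\eps$.
\end{proposition}

For $\re z>\beta$ we have $\Lc_0\tau^z=\chi(z)\tau^z$, where $\chi(z)=\int_0^{1/2}w(x)(1-x^z-(1-x)^z)\dd x$. We need the following fact, which is proved after the proposition.

\begin{lemma}\label{symbol}
For some $\theta\in(0,1/100]$, the functions $1/\chi$ and $1/((z-\beta)\chi)$ extend holomorphically to $\re z\ge-2\theta$, except for simple poles at $0$ and $1$. They are bounded at infinity in this half-plane.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $\|F\|_\Yc\le1$, and extend $F$ by zero. Let $F^\flat$ be its convolution, in the variable $y=\log\tau$, with a smooth probability density supported in $(0,\nu)$. We treat $F^\flat$ and $F-F^\flat$ separately.

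Multiply each of the two functions of Lemma \ref{symbol} by the Laplace transform of the mollifier, invert the transform, and shift the contour to $\re z=-2\theta$. This gives two smooth kernels $k_1,k_2$ supported in $y\ge0$. There, each is a combination of $e^y$ and $1$, plus a remainder which is $O(e^{-2\theta y})$ together with its derivative. The function $\varphi^\flat=k_1*f+Dk_2$ solves $\Lc_0\varphi^\flat=F^\flat$, and it has the form $a+q\tau+\delta$ with $|a|+|q|+\tau^\theta(|\delta|+\tau|\delta'|)\le C_\nu$. Hence
$$\|\varphi^\flat\|_\Xc\le C_\nu,\qquad\|\Lc_\eps\varphi^\flat-F^\flat\|_\Yc\le C_\nu\eps .$$

Next, write
$$F-F^\flat=O(\nu)\tau^\beta+\tau^\beta\sum_{n\ge0}f_n,$$
where $O(\nu)$ is a constant and $f_n$ is supported in $[2^n,2^{n+1}]$. We have $|f_n|\lesssim2^{-n(\beta+\theta)}$, and the integral of $f_n$ over any interval is $O(\nu2^{n(1-\beta-\theta)})$. Consider
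$$P\psi=\eps\psi'+\int_0^\infty\xi^{-1-\beta}\big(\psi(\tau)-\psi(\tau-\xi)\big)\dd\xi,$$
whose symbol is $\eps z+c_\beta z^\beta$ with $c_\beta>0$. Its causal Green function is the Mittag-Leffler function $\mathcal G=\eps^{-1}E_{1-\beta}(-c_\beta\tau^{1-\beta}/\eps)$, which is positive and decreasing \cite{P}. We have $\mathcal G(0)=1/\eps$, and evaluating its Laplace transform at $1/x$ gives $\int_0^x\mathcal G\lesssim x^\beta$. Therefore $\psi_n=\mathcal G*f_n$ satisfies
$$\eps|\psi_n'|+\frac{|\psi_n(\tau)-\psi_n(\tau-x)|}{x^\beta}\lesssim2^{-n(\beta+\theta)},\qquad|\psi_n|\lesssim\nu^\beta2^{-n\theta}.$$
For the last bound, split the convolution at $\nu2^n$ and integrate by parts beyond this point.

Let $\varphi_n=\vartheta(2^{-n}\tau)\psi_n$, where $\vartheta$ is smooth, equal to $1$ for $\tau\le2$ and to $0$ for $\tau\geq4$. Then $\|\sum\varphi_n\|_\Xc\lesssim1$. The function $\Lc_\eps\varphi_n$ vanishes for $\tau<2^n$. Since $w-x^{-1-\beta}$ is integrable, we have on $[2^n,2^{n+3}]$
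$$\Lc_\eps\varphi_n=\tau^\beta\vartheta(2^{-n}\tau)P\psi_n+O(\sup|\psi_n|)=\tau^\beta f_n+O(\nu^\beta2^{-n\theta}).$$
For $\tau>2^{n+3}$, only the term $\varphi_n(x\tau)$ contributes, and
$$\Lc_\eps\varphi_n=\ell_n\tau^\beta+O\big(\nu^\beta2^{-n\theta}(2^n/\tau)^{1-\beta}\big),\qquad \ell_n=-\int\xi^{-1-\beta}\varphi_n=O(\nu^\beta2^{-n(\beta+\theta)}).$$
Summing over $n$, we find that the linear map $\mathcal PF=\varphi^\flat+\sum\varphi_n$ satisfies $\|\Lc_\eps\mathcal PF-F\|_\Yc\le C\nu^\beta+C_\nu\eps$. This is at most $1/2$ if we choose first $\nu$ and then $\eps$ small. We take $\mathcal S=\mathcal P(\Lc_\eps\mathcal P)^{-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{symbol}]
For $0<y<1$, set
$$H(y)=\int_0^{1/2}w(x)\min(x,y,1-y)\dd x,\qquad\jj(y)=(1-\beta)\frac{H(y)}y-H'(y).$$
When $\re z>1$, we have $1-x^z-(1-x)^z=z(z-1)\int_0^1y^{z-2}\min(x,y,1-y)\dd y$. An integration by parts then gives
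\begin{equation}\label{factor}
\chi(z)=\frac{z(z-1)}{z-\beta}\,\hat\jj(z),\qquad\hat\jj(z)=\int_0^1y^{z-1}\jj(y)\dd y .
\end{equation}
By \eqref{fp}, $H'(y)=y^{-\beta}/\beta+O(y^{1-\beta})$ near $0$. Thus $\jj=O(y^{1-\beta})$, and $\hat\jj$ is holomorphic for $\re z>\beta-1$.

We claim that $\jj'>0$. Since $H''=-w(\min(y,1-y))$, we have $\jj'=y^{-1-\beta}(m-\bar m)$, where
$$m(y)=\begin{cases}(1-y)^{-\alpha},&y\le1/2,\\ y^{-2}(1-y)^{-1-\beta},&y\ge1/2,\end{cases}\qquad\bar m(y)=\frac{1-\beta}{y^{1-\beta}}\int_0^yx^{-\beta}m(x)\dd x .$$
The function $\bar m$ is a mean of $m$ over $(0,y)$, and $m$ increases except on $[1/2,2/\alpha]$, where it decreases. It is therefore enough to check that $m>\bar m$ on this interval. There $m\ge27/4$. On the other hand, $m\le2^\alpha<10$ on $(0,2/\alpha]$ and $m<2.6$ on $(0,1/4)$, an interval whose weight in the mean is $(4y)^{\beta-1}>0.48$. Hence $\bar m<6.5$, and the claim follows.

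We conclude as in the Enestr\"om--Kakeya theorem. We have $\hat\jj(0)>0$, and
$$z\hat\jj(z)=\int_0^1(1-y^z)\,\jj'(y)\dd y$$
has positive real part for $\re z\ge0$, $z\ne0$. Since $\int_0^1\jj'=\infty$, the Riemann--Lebesgue lemma shows that this real part tends to infinity with $|z|$ in $\re z\ge-1/50$. So $\hat\jj$ has no zero in $\re z\ge-2\theta$ if $\theta$ is small, and the lemma follows from \eqref{factor}.
\end{proof}

\section{A priori estimates}\label{secapriori}

By Galilean invariance, we assume that $v_0=0$, and we put $c=D_1'(0)\neq0$. In this section $\eps$ is fixed and $T$ is large. Constants may depend on $\eps$, $\delta_0$, $\eta$ and $W$, but not on $T$. We write $t_0=\tau_0T$ and $\tau=t/T$.

We first define the data. Let $J_0=2\pi\delta_0\eta(0)$ and $B_0=c/(\eps W_1^2J_0)$. For $p_0\in\C$ with $|p_0|\le1$, set
\begin{align*}
h_{p_0}&=\eta(v)\Big(1+2\delta_0\cos x+\frac2T\re(\varsigma e^{i\xi_*v})+2\re\big(e^{ix}S(v)\big)\Big),\\
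S(v)&=\frac{1}{2\pi\eta(0)}\,\frac{cB_0}{\eps T^5}\int e^{p_0\xi/T}\sigma(\xi/T)e^{i\xi v}\dd\xi .
\end{align*}
Here $\xi_*$ is a large fixed number, and $\varsigma\in\C$ is chosen so that $h=h_{p_0}$ satisfies
\begin{equation}\label{tuning}
TW_1\int_0^\infty\xi\,(\hat h_0-\hat\eta)(\xi)\dd\xi=c\Big(\frac{d_*}\eps-p_0\Big).
\end{equation}
This is possible because the left side is real-linear in $\varsigma$ and equals $2\pi W_1\eta(0)\xi_*\varsigma+O(|\varsigma|)$.

We consider all data $h=h_{p_0}+\tilde h$ with $\|\tilde h\|<T^{-2}$ that still satisfy \eqref{tuning}. Let $\hat h^s$ be the contribution of $S$ to $\hat h$, restricted to $|\xi|\le2T$. Then
\begin{equation}\label{split}
\hat h=\hat h^a+\hat h^s,\qquad|\hat h^a_k(\xi)|\lesssim e^{-10|k|-c_0|\xi|},\qquad|\hat h_k^s(\xi)|\lesssim T^{-5}\mathbf 1_{|k|=1,\,|\xi|\le2T}.
\end{equation}

Next we remove the exponential factor. Let $|p|\le1$, $\lambda=p/T$ and $q=p-p_0$. The functions $u_l=e^{-\lambda lt}\zeta_l$ and $G_k=e^{-\lambda\xi}\hat g_k$ again satisfy
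\begin{equation}\label{G}
\partial_tG_k(t,\xi)=-\sum_{l\ne0}lW_l\,u_l(t)(\xi-kt)G_{k-l}(t,\xi-lt),\qquad G_k(t_0,\xi)=e^{-\lambda\xi}\hat h_k(\xi),
\end{equation}
and $u_k(t)=G_k(t,kt)$. The reality condition becomes $u_{-l}=e^{2l\tau\re p}\,\overline{u_l}$ for $l\ge1$. We replace it by
\begin{equation}\label{real}
u_{-l}=\varpi^l\,\overline{u_l},\qquad\varpi=\min\big(e^{2\tau\re p},(1+\tau)^{1/10}\big).
\end{equation}
The modified system will be solved for all times. It is equivalent to \eqref{vlasov} for $t<t_*$.

We shall use the weights
$$\omega(t)=T+t,\qquad\rho(t)=8+(T/\omega(t))^{0.05},\qquad\Omega_k(t)=e^{k\rho(t)}\omega(t)^{\kappa k},\qquad\kappa=1.15.$$
Note that $\omega(t)\lesssim t$ for $t\ge t_0$. Note also that $\varpi^l$ and its derivative in $p$ are bounded by $\omega^{\kappa l}$.

\subsection{Estimate of the profile}
For a time $s\geq t_0$ and a frequency $(m,\xi)$, let
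$$\Gamma=\max\Big(1,|m|,\frac{|\xi+mT|}{\omega(s)}\Big),\qquad\Theta=\begin{cases}\omega(s)^m\big(1+\min(\xi-ms,s)\big)&\text{if }m\ge0,\ \xi\ge ms,\\1&\text{otherwise.}\end{cases}$$

\begin{proposition}\label{profile}
Suppose that the $u_l$ are given functions such that, with $l_+=\max(l,0)$,
\begin{equation}\label{fields}
|u_l(t)|\le n_l\,e^{-|l|\rho(t)}\omega(t)^{-2.05-\kappa l_+},\qquad\sum_{l\neq0}n_l\lesssim T^{-0.8}.
\end{equation}
Then the solution of \eqref{G} is $G=G^0+G^1$, where $G^0=e^{-\lambda\xi}\hat h^a$ and
$$e^{\rho(s)\Gamma}\Theta^\kappa|G^0_m(\xi)|\lesssim e^{-|m|-c_0|\xi|/2},\qquad e^{\rho(s)\Gamma}\Theta^\kappa|G^1_m(s,\xi)|\lesssim\frac{T^{-0.8}\,\pi_m}{(T+|\xi|/\Gamma)^{1.05}},$$
for some numbers $\pi_m\geq0$ with $\sum\pi_m\le1$.
\end{proposition}

\begin{proof}
Iterating \eqref{G}, we write $G_m(s,\xi)$ as the sum, over $n\ge0$ and $l_1,\dots,l_n$, of
\begin{equation}\label{dyson}
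\int_{t_0<s_1<\dots<s_n<s}G_{k_0}(t_0,\xi_0)\prod_{i=1}^nl_iW_{l_i}u_{l_i}(s_i)\,(k_{i-1}s_i-\xi_{i-1})\dd s_1\cdots\dd s_n ,
\end{equation}
where $k_i=k_{i-1}+l_i$, $\xi_i=\xi_{i-1}+l_is_i$ and $(k_n,\xi_n)=(m,\xi)$. Let $\Pi=\prod_i\omega(s_i)^{(l_i)_+}$. We first show that
\begin{equation}\label{path}
\Theta\le\Pi\,\Psi,\qquad\text{with }\Psi=(1+|\xi_0|)^2e^{c_0|\xi_0|/4}\text{ for }\hat h^a\quad\text{and}\quad\Psi=CT^2\text{ for }\hat h^s.
\end{equation}

We may assume that $m\ge0$ and $\xi\ge ms$. Put $r=\min(\xi-ms,s)$. List as $x_1,x_2,\ldots$ the times $s_i$ with $l_i>0$, each repeated $l_i$ times. Their sum is at least $\xi-|\xi_0|$. Write $|\xi_0|=Ns+r_0$ with $N$ an integer and $0\le r_0<s$, and add $N$ copies of $s$ to the list. This multiplies $\Pi$ by $\omega(s)^N\le e^{c_0|\xi_0|/4}$, and the new sum is at least $ms+r-r_0$.

The function equal to $\log\omega$ on $(0,s]$ and to $0$ at $0$ is concave and increasing. So the product is smallest when all the $x_i$ but one are $0$ or $s$. It is thus at least $\omega(s)^m(1+r-r_0)$ if $r\ge r_0$, and at least $\omega(s)^m/(1+r_0)$ otherwise. In both cases it is at least $\Theta/(1+r_0)^2$. This proves \eqref{path} for $\hat h^a$, and also for $\hat h^s$ when $s>2T$.

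For $\hat h^s$ and $s\le2T$, the original list has at least $m-1$ entries and its sum is at least $ms-2T$. Concavity gives
$$\log\Pi\ge(m-1)\log T+(m-2T/s)\log(\omega(s)/T)\ge m\log\omega(s)-\log T-2,$$
which completes the proof of \eqref{path}.

Now let $L_0=1+|k_0|+|\xi_0|/T$, $L_i=L_{i-1}+|l_i|$ and $s_0=t_0$. Then
$$|k_{i-1}s_i-\xi_{i-1}|\le2L_{i-1}\omega(s_i),\qquad\Gamma\le L_n,\qquad|\xi|\le L_n\omega(s_n),$$
$$L_0\rho(s_0)+\sum_i|l_i|\rho(s_i)=L_n\rho(s_n)+\sum_iL_{i-1}\big(\rho(s_{i-1})-\rho(s_i)\big).$$
Set $A_{k_0}(\xi_0)=|G_{k_0}(t_0,\xi_0)|e^{9L_0}\Psi^\kappa$, separately for each part of the data. By \eqref{split}, $\sum_{k_0}\int L_0A_{k_0}\dd\xi_0\lesssim1$. The integrand of \eqref{dyson} is bounded by
$$A_{k_0}(\xi_0)\,\Theta^{-\kappa}e^{-\rho(s)L_n}\prod_{i=1}^n\frac{Cn_{l_i}}{|l_i|}\,\frac{L_{i-1}}{\omega(s_i)^{1.05}}\,e^{-L_{i-1}(\rho(s_{i-1})-\rho(s_i))}.$$
For $n=0$, this gives the estimate of $G^0$. It also shows that $\hat h^s$ obeys the estimate of $G^1$, since $T^{2\kappa-5}\le T^{-1.85}$.

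For $n\ge1$, we replace the variable $s_n$ by $\xi_0$, with Jacobian $1/|l_n|$. In the last factor, we use
$$\frac{e^{-\rho(s)L_n}}{\omega(s_n)^{1.05}}\lesssim\frac{e^{-\rho(s)\Gamma}}{(T+|\xi|/\Gamma)^{1.05}},\qquad L_{n-1}\le L_0\prod_{i<n}2|l_i| .$$
We then integrate in $s_{n-1},\dots,s_1$, in this order. Since $\omega^{-1.05}\lesssim|\rho'|$, each of these integrals contributes at most $Cn_{l_i}/|l_i|$. What remains is $\prod_i(Cn_{l_i})\int L_0A_{k_0}\dd\xi_0$, which does not depend on $(s,\xi)$. Its sum over $n\ge1$, $k_0$ and the $l_i$ is $O(T^{-0.8})$.
\end{proof}

\subsection{Estimate of the higher modes}
Integrating \eqref{G}, we get for $k\ge1$
\begin{equation}\label{volterra}
G_k(t,kt)=G_k(t_0,kt)-(e^{-\lambda k\cdot}K_k)*u_k-\sum_{l\ne0}I_{k,l}(t),
\end{equation}
$$I_{k,l}(t)=lW_l\int_{t_0}^tk(t-s)\,u_l(s)\,G_{k-l}(s,kt-ls)\dd s,$$
where, for $l=k$, the function $e^{-\lambda\xi}\hat\eta$ is subtracted from $G_0$.

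We recall the Paley--Wiener theorem \cite[Chapter 2]{GLS}. Suppose that $e^{at}K\in L^1(\R_+)$ and that its Laplace transform satisfies $1+\tilde K\ne0$ in $\re z\ge-a$. Then $(1+\tilde K)^{-1}=1+\tilde r$ with $e^{at}r\in L^1(\R_+)$. For $k\geq2$, the resolvents $r_k$ of $K_k$ therefore satisfy $\|e^{c_1kt}r_k\|_{L^1}\lesssim1$ for some $c_1>0$. Indeed, we use {\bf (H)} for bounded $k$ and a Neumann series for large $k$.

\begin{proposition}\label{high}
Let $|u_1|\lesssim T^{-4}\tau^{-\alpha}$ on $[t_0,\infty)$. There is a unique family $(u_k)_{k\ge2}$ with
\begin{equation}\label{ball}
\sum_{k\ge2}\sup_t\omega^{2.25}\Omega_k|u_k|\le T^{-1.55}
\end{equation}
such that the solution of \eqref{G}--\eqref{real} satisfies $u_k(t)=G_k(t,kt)$ for $k\ge2$. Moreover,
\begin{equation}\label{echo}
\sum_{l\ne1}|I_{1,l}(t)|\lesssim T^{-5.1}\tau^{-3.55}.
\end{equation}
\end{proposition}

\begin{proof}
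As $\alpha>3.2$, the bound \eqref{fields} holds on the ball \eqref{ball}. Let $N_l(t)=n_l\omega(t)^{-2.05}$ for $l\le1$. For $l\ge2$, let $N_l(t)$ be $\omega(t)^{-2.25}$ times the term of index $l$ in \eqref{ball}. With $m=k-l$, we claim that
\begin{equation}\label{cases}
\Omega_k(t)|I_{k,l}(t)|\lesssim N_l(t)\times\begin{cases}e^{-|m|}\omega(t)^{-0.15},&l>k,\\T^{-0.8},&l=k,\\T^{-0.8}(\pi_m+e^{-m})\,\omega(t)^{-0.2},&1\le l<k,\\T^{-0.8}(\pi_m+e^{-m})\,\omega(t)^{-1.35},&l\le-1.\end{cases}
\end{equation}

Put $j=k(t-s)/\omega(s)$. The frequency in $I_{k,l}$ is $\xi=ms+j\omega(s)$, so $\Gamma=\max(1,|m|,|m+j|)$. Thus $m-\Gamma\le-j$, and $m-\Gamma\le-j/2-|m|$ when $m<0$. We also have $\Omega_k(t)\le e^{\kappa j}\Omega_k(s)$ and $\omega(t)\le(1+j)\omega(s)$. Since $\rho\geq8$, the exponential weights leave a factor $e^{-2j}$, and a further factor $e^{-8|m|}$ when $m<0$. These absorb all powers of $1+j$, and all powers of $\Gamma$ when $m\le0$. In particular, fixed powers of $\omega(s)$ may be replaced by those of $\omega(t)$.

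For $l\geq1$, the remaining factor in front of the right sides in Proposition \ref{profile} is $k(t-s)\omega(s)^{\kappa m}\Theta^{-\kappa}$. We examine it in each case.
\begin{itemize}
\item If $m<0$, it is at most $j\omega^{1-\kappa}$, and those right sides have bounded integrals in $s$.
\item If $m\ge0$, it is at most $(1+k(t-s))^{1-\kappa}$, up to powers of $1+j$. For $m=0$, the right sides have integral $O(T^{-0.8})$, because $|\hat h_0-\hat\eta|\lesssim T^{-1}e^{-c_0|\xi|}$.
\item For $m\ge1$, we have $\xi/\Gamma\ge s$, so the right sides are $O(T^{-0.8}(\pi_m+e^{-m})\omega^{-1.05})$. The integration in $s$ costs $\omega^{2-\kappa}=\omega^{0.85}$.
\end{itemize}
For $l\le-1$, the last computation applies with an additional factor $\omega^{-\kappa|l|}$. This proves \eqref{cases}.

Convolution with $e^{-\lambda kt}r_k$ is bounded in the norm of \eqref{ball}, and the terms $G_k(t_0,kt)$, $k\geq2$, are exponentially small in $T$ in this norm. By \eqref{cases}, the map obtained by applying the resolvents to \eqref{volterra} sends the ball into a ball of radius $C(T^{-1.6}+T^{-1.7})$. The terms \eqref{dyson} are multilinear in the $u_l$, so the same estimates apply to differences and give a Lipschitz constant $O(T^{-0.15})$. The contraction principle applies. Finally, \eqref{echo} is \eqref{cases} for $k=1$.
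\end{proof}

\subsection{Estimate of the first mode}
We apply the Paley--Wiener theorem to $(z+1)D_1(z)/z$, which has no zero in $\re z\ge0$. It gives $cz/D_1(z)=1+z\tilde{\mathfrak r}(z)$, where $\mathfrak r$ is a measure on $[0,\infty)$ with an exponential moment.

Let $\gamma=\beta+\theta<1/4$. For a Lipschitz function $B$ that vanishes for $\tau\le\tau_0$, set
$$\|B\|_\sharp=\sup_{\tau\ge\tau_0}\Big(\tau^\alpha|B|+\tau^{\alpha+\gamma}|B'|+\tau^{\alpha+\gamma}\sup_{0<x\le\tau/2}\frac{|B(\tau)-B(\tau-x)|}{x^\gamma}\Big).$$
We look for the first mode in the form
\begin{equation}\label{ansatz}
u(t)=u_1(t)=\frac{B_0}{T^4}\Big(B(\tau)+\frac1T\int e^{-\lambda s}(B'+pB)(\tau-s/T)\,\mathfrak r(\mathrm{d} s)\Big),
\end{equation}
which is chosen so that
\begin{equation}\label{inverse}
u+(e^{-\lambda\cdot}K_1)*u=cB_0T^{-5}(B'+pB).
\end{equation}

\begin{proposition}\label{reduction}
Let $\|B\|_\sharp\lesssim1$. Define $u$ by \eqref{ansatz} and the other modes by Proposition \ref{high}. Then the equation $u(t)=G_1(t,t)$ is equivalent to
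\begin{equation}\label{reduced}
\eps B'+(d_*+\eps q+d_1)B=(1+d_2)\,Q(B,B)+e^{-q\tau}\sigma+R,
\end{equation}
where the numbers $d_1,d_2$ and the function $R$ satisfy
$$|d_1|+|d_2|+\sup_{\tau\ge\tau_0}\tau^{\alpha+\gamma}|R|\lesssim T^{-0.1}.$$
In this norm, they are Lipschitz functions of $(B,p,p_0,T^2\tilde h)$ with constant $O(T^{-0.1})$.
\end{proposition}

\begin{proof}
By \eqref{ansatz}, there is a number $d_3=O(1/T)$ such that
\begin{equation}\label{uB}
u=B_0T^{-4}(1+d_3)B+O(T^{-5}\tau^{-\alpha-\gamma}).
\end{equation}
It follows that
\begin{equation}\label{holder}
|u(t)-u(t-\xi)|\lesssim T^{-4}\tau^{-\alpha-\gamma}\big((1+\xi)/T\big)^\gamma,\qquad0\le\xi\le t/2 .
\end{equation}
Call a function \emph{admissible} if it is the sum of $O(T^{-5.1}\tau^{-\alpha-\gamma})$ and of $u$ times a constant $O(T^{-1.1})$. We evaluate \eqref{volterra} for $k=1$, modulo admissible terms.

The terms with $l\ne1$ are admissible by \eqref{echo}. Since $\int\hat\eta=2\pi\eta(0)$, the free term is
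$$G_1(t_0,t)=\frac{cB_0}{\eps T^5}e^{-q\tau}\sigma+O\big(T^{-6}\mathbf 1_{t\le2T}+e^{-c_0t/2}\big).$$
Using \eqref{G} for $G_0$, we write $I_{1,1}=K_0*u-I[\mm]$, where $K_0(\xi)=W_1\xi e^{-\lambda\xi}(\hat h_0-\hat\eta)(\xi)$ and
$$I[\mm](t)=\int_{s+\xi\le t}u(t-\xi)\dd\mm,\qquad\mathrm{d}\mm=W_1\xi^2\sum_{l\neq0}lW_l\,u_l(s)\,G_{-l}(s,\xi-ls)\dd s\dd\xi,$$
with $s\ge t_0$ and $\xi\ge0$. By \eqref{tuning} and \eqref{holder}, $K_0*u-cT^{-1}(d_*/\eps-p_0)u$ is admissible. It remains to compute $I[\mm]$.

\smallskip
\emph{Step 1: negligible measures.} Call a measure $\mm'$ \emph{negligible} if
$$\int(1+\xi/s)^4(s/T)^\gamma\dd|\mm'|\lesssim T^{-1.1}.$$
Then $I[\mm']$ is admissible. To see this, we compare it with $u(t)\int\mathrm{d}\mm'$. Where $s+\xi\le t/2$, we use \eqref{holder}. Elsewhere, $(1+\xi/s)^\gamma(s/T)^\gamma\gtrsim\tau^\gamma$, while $|u(t-\xi)|\lesssim T^{-4}\tau^{-\alpha}(1+\xi/s)^\alpha$ as long as $s+\xi\le t$.

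We multiply the density of $\mm$ by $(1+\xi/s)^4$ and integrate in $\xi$, using Proposition \ref{profile}. The terms with $l\ge2$ give $O(T^{-1.55}\omega^{-2.55})$. The terms with $l\le-1$, for which $\Theta\ge\omega$, give $O(T^{-1.6}\omega^{-1.25})$. Both are negligible, because $\gamma<1/4$.

\smallskip
\emph{Step 2: concentration on the diagonal.} For $l=1$, put $y=\xi-s$. Proposition \ref{profile} gives
$$|G_{-1}(s,y)|\lesssim e^{-|y|/\omega(s)}N(y),\qquad N(y)=e^{-c_0|y|/4}+T^{-0.8}(T+|y|)^{-1.05}.$$
We have
\begin{equation}\label{N}
\int\min(1,|y|/s)N(y)\dd y\lesssim T^{-0.85}(s/T)^{-0.05},\qquad\int s^2|u(s)|(s/T)^{\gamma-0.05}\dd s\lesssim T^{-1}.
\end{equation}
Up to negligible measures, we may therefore restrict to $|y|\le s/2$ and replace $\xi^2$ by $s^2$.

Next we replace $\mathbf 1_{2s+y\le t}\,u(t-s-y)$ by $\mathbf 1_{2s\le t}\,u(t-s)$. Where both indicators equal one, \eqref{holder} bounds the error by a constant times
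$$T^{-4}\tau^{-\alpha-\gamma}\int s^2|u(s)|\int_{|y|\le s/2}N(y)\Big(\frac{1+|y|}T\Big)^\gamma\dd y\dd s\lesssim T^{-5-\gamma}\tau^{-\alpha-\gamma}.$$
Where only one does, $|2s-t|\le|y|$, and both $s$ and the argument of $u$ are comparable to $t$. The error is then at most a constant times
$$t^2T^{-8}\tau^{-2\alpha}\int_{|y|\le t}|y|N(y)\dd y\lesssim T^{-5.85}\tau^{-\alpha-\beta-0.05}.$$
Modulo admissible terms, we have obtained
$$I[\mm]=W_1^2\int_{0}^{t/2}J(s)\,s^2u(s)u(t-s)\dd s,\qquad J(s)=\int_{|y|\le s/2}G_{-1}(s,y)\dd y .$$

\smallskip
\emph{Step 3: conclusion.} By \eqref{G}, \eqref{fields} and Proposition \ref{profile}, $|J'(s)|\lesssim T^{-0.8}\omega(s)^{-1.05}$. Also $J(t_0)=J_0+O(1/T)$. By \eqref{N}, replacing $J(s)$ by $J(\infty)=J_0+O(T^{-0.85})$ costs a negligible measure carried by $\xi=s$.

We now insert \eqref{uB}. Its remainder gives a negligible measure in the factor $u(s)$, and an admissible term in the factor $u(t-s)$. We multiply $u-G_1(t,t)$ by $\eps T^5/(cB_0)$ and use \eqref{inverse}. Since $\eps W_1^2J_0B_0=c$, this gives \eqref{reduced}.

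As for the Lipschitz bound, each error above is a convergent sum of real-multilinear expressions in $B$, the $u_l$ and the data, and was estimated term by term. A difference is estimated in the same way, by changing one factor at a time. This only multiplies the term of order $n$ in \eqref{dyson} by $n+1$. Apart from the explicit terms of \eqref{ansatz} and \eqref{reduced}, the parameter $p$ enters in two ways. The first is through the exponential factors in the data and kernels, whose derivatives cost a harmless factor $|\xi|/T$. The second is through $\varpi^l$, whose derivative preserves \eqref{fields}. Finally, the derivatives of the data in $p_0$ and $T^2\tilde h$ satisfy the same bounds as the corresponding terms of the data.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secthm}

We solve \eqref{reduced} for $B$ and $p$ by a contraction argument. We shall choose a constant $K$, then $\eps$ small, and finally $T$ large.

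\smallskip
\emph{The unknowns.} Let $|\re p_0|,|\im p_0|<2K\eps$. The unknowns are a Lipschitz function $Y$ on $(0,1]$ that vanishes on $(0,\tau_0]$, and a function $\varphi=a+q\tau+\delta\in\Xc$. They range in the set
$$\|Y-b_*\|_\Lambda\le T^{-0.05},\qquad\|\varphi\|_\Xc\le K\eps,$$
where $\|Y\|_\Lambda=\sup e^{-\Lambda\tau}|Y'|$ and $\Lambda$ depends only on $\eps$. We use the norm $T^{0.05}\|Y\|_\Lambda+\|\varphi\|_\Xc$. To these unknowns we associate $p=p_0+q$ and $B=(1+a)b$, where
$$b=\frac{e^{-q\tau}Y}{1+a}\ \text{ for }\tau\le1,\qquad b=b_0(1+\delta)+\big(b(1)-1+a+q\big)(2-\tau)_+\ \text{ for }\tau>1.$$
This function is continuous because $\delta(1)=-a-q$, and $\|B\|_\sharp\le C(\eps)$. So Proposition \ref{reduction} provides $d_1$, $d_2$ and $R$.

\smallskip
\emph{The interval $\tau\le1$.} Since $Q(e^{-q\tau}Y,e^{-q\tau}Y)=e^{-q\tau}Q(Y,Y)$, equation \eqref{reduced} reads
$$\eps Y'=-(d_*+d_1)Y+(1+d_2)Q(Y,Y)+\sigma+e^{q\tau}R .$$
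We define the new $Y$ by integrating the right side from $\tau_0$. When $d_1$, $d_2$ and $R$ are dropped, this Volterra map fixes $b_*$ and has Lipschitz constant $C(\eps)/\Lambda\le1/4$. The dropped terms and their Lipschitz constants are $O(T^{-0.1})$.

\smallskip
\emph{The interval $\tau\ge1$.} Put $A=(1+a)(1+d_2)$ and $D=(d_*+\eps q+d_1)/A-\int_0^\infty\xi^2b$. Then \eqref{reduced} reads
\begin{equation}\label{tail}
\frac\eps Ab'+Db-\tilde Q(b,b)-\frac{e^{-q\tau}\sigma+R}{(1+a)A}=0 .
\end{equation}
Let $\mathcal E$ be $\tau^{\alpha+\beta}$ times the left side of \eqref{tail}, with $Db$ replaced by $Db_0$. We claim that
\begin{equation}\label{defect}
\|\mathcal E-\Lc_\eps\varphi\|_\Yc\le C_1\eps+C_K\eps^2|\log\eps|,
\end{equation}
where $C_1$ does not depend on $K$. In the proof of this claim, constants may depend on $K$ but not on $\eps$. Terms that tend to zero as $T\to\infty$ are included in $O(\eps^2)$.

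Write $b=b_0(1+\delta)+b_1$ on $(0,\infty)$, and recall that $\delta=-a-q\tau$ on $(0,1]$. Then $b_1$ vanishes for $\tau\ge2$, it satisfies $\tau^\alpha|b_1|\lesssim\mathbf 1_{\tau\le3\tau_0}+\eps^2$, and its Lipschitz norm on $[1/2,2]$ is $O(\eps^2)$. By \eqref{fp}, $\tilde Q(b_0,b_0)=0$ and
$$\tau^{\alpha+\beta}\big(\tilde Q(b_0,b_0\delta)+\tilde Q(b_0\delta,b_0)\big)=-\Lc_0\varphi-\mathcal M\tau^\beta,$$
$$\mathcal M=\mathrm{f.p.}\!\int_0^\infty\frac{\delta(\xi)}{\xi^{1+\beta}}\dd\xi=\frac a\beta-\frac q{1-\beta}+\int_1^\infty\frac{\delta(\xi)}{\xi^{1+\beta}}\dd\xi .$$

We turn to the other terms of $\tilde Q(b,b)$. For $\tau\ge1$ and $\xi\le\tau/2$, the increment of $b_0\delta$ between $\tau-\xi$ and $\tau$ is $O(\tau^{-\alpha-\gamma}\min(\eps\xi^\beta,\xi))$, and that of $b$ is $O(\tau^{-\alpha-\gamma}\xi)$. Since $|\delta(\xi)|\lesssim\eps\min(1,\xi^{-\theta})$ and $\tau_0^{1-\beta}\le\eps^2$, we get
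$$|\tilde Q(b_0\delta,b_0\delta)|+|\tilde Q(b_1,b)|+|\tilde Q(b-b_1,b_1)|\lesssim\eps^2|\log\eps|\,\tau^{-\alpha-\gamma}.$$

Next, $d_*=\int_0^1\xi^2b_*+1/\beta$, and therefore
$$D=\frac1{1+a}\int_0^1\xi^2b_*(1-e^{-q\xi})\dd\xi-\frac a\beta-\int_1^\infty\frac{\delta}{\xi^{1+\beta}}\dd\xi+O(\eps^2)=-\mathcal M+O(\eps^2).$$
Finally, in the space $\Yc$,
$$\frac{\eps}{A}\tau^{\alpha+\beta}b'=\eps\tau^\beta\varphi'-\alpha\eps\tau^{\beta-1}+O(\eps^2).$$
Together with $|\sigma|\le C\eps$ on $[1,3/2]$, these estimates prove \eqref{defect}. Applied to differences, they show that $\mathcal E-\Lc_\eps\varphi$ has Lipschitz constant $C_K\eps|\log\eps|$ in $\varphi$, and $C(\eps)$ in $Y$ for the norm $\|\cdot\|_\Lambda$.

We define the new $\varphi$ as $\mathcal S(\Lc_\eps\varphi-\mathcal E)$, and we take $K=2C_0C_1$. For $\eps$ small and then $T$ large, the resulting map on $(Y,\varphi)$ is a contraction of our set. At its fixed point, $\mathcal E=0$. As $\|b\|_\sharp<\infty$, we have $\tau^{-\beta}\mathcal E\to D$ when $\tau\to\infty$. Hence $D=0$, so \eqref{tail} holds, and \eqref{reduced} is satisfied for all $\tau\geq\tau_0$.

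\smallskip
\emph{Proof of} (ii). By Propositions \ref{high} and \ref{reduction}, $u_k(t)=G_k(t,kt)$ for all $k\ge1$. Thus $\hat g=e^{\lambda\xi}G$, with $\lambda=p/T$, solves \eqref{vlasov} for $t<t_*$. It is analytic: on bounded time intervals, the true modes $\zeta_l$ are $O(T^{-|l|})$, and they transport the analytic datum $h$. By \eqref{uB}, the first estimate in \eqref{law} holds with
$$Z=B_0T^{\alpha-4}(1+a)(1+d_3).$$
The second follows from \eqref{ball} and $|e^{\lambda t}|\le(1+\tau)^{1/20}$.

\smallskip
\emph{Proof of} (i). Let $\Uc$ be the set of the data considered above. Formula \eqref{tuning} defines $p_0$ as a continuous affine function of $h$, and $p_0\mapsto h_{p_0}$ is smooth. So $\Uc$ is open, and $(p_0,\tilde h)$ are bi-Lipschitz coordinates on it.

These parameters enter the contraction only through $d_1$, $d_2$ and $R$. Consequently $q$ is a Lipschitz function of them, with constant $O(T^{-0.05})$ in $p_0$. Hence $\re p=\re p_0+\re q$ increases with $\re p_0$, with slope between $1/2$ and $3/2$. It changes sign because $|q|\le K\eps$. It follows that $\Sigma$ is a Lipschitz graph over $(\im p_0,\tilde h)$, and that $|\re\lambda|\asymp\operatorname{dist}(h,\Sigma)$.

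The curve $h_{p_0}$, with $p_0$ real, crosses $\Sigma$. It satisfies $|h_{p_0}-\eta|\le3\delta_0\eta$, since $|\varsigma|\le C(\eps)$ and $|S|\le C(\eps)T^{-4}$.

Lastly, the functions $D_k$ of the $x$-average of $h$ differ from those of $\eta$ by $O(1/T)$ in $\re z\ge-c_0/2$. By {\bf (H)}, \eqref{tuning} and Rouch\'e's theorem, their only zero near the closed right half-plane is at $-(d_*/\eps-p_0)/T+O(T^{-2})$. This point has negative real part, so the Penrose criterion holds. \qed

\section{Proof of Corollary \ref{cor}}\label{seccor}

By \eqref{law}, $\|\partial_x\phi\|_{L^\infty}=2|W_1\zeta_1|(1+O(1/t))$. This gives (a) and the first assertion of (b).

Let $h\in\Sigma$, so that $|\hat g|=|G|$. Since $|\xi-ms|\le2\Gamma\omega(s)$, equation \eqref{G} and Proposition \ref{profile} give
$$\sum_k\int|\partial_t\hat g_k(t,\xi)|\dd\xi\lesssim t^{-1.05}.$$
So $g(t)$ converges uniformly to some $g^\infty$, and $f(t)$ converges in the sense of distributions to the $x$-average $\eta^\infty$ of $g^\infty$.

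Now divide \eqref{volterra} for $k=1$ by $u(t)$, and let $t\to\infty$. The free term and the terms \eqref{echo} disappear. The ratio $u(t-\xi)/u(t)$ tends to $1$. For $s+\xi\le t$, it is $O((1+\xi/s)^\alpha)$, which is integrable for $|\mm|$. By dominated convergence,
$$0=D_1(\lambda)+\int_0^\infty K_0-\int\mathrm{d}\mm=1+W_1\int_0^\infty\xi\,\hat\eta^\infty(\xi)\,e^{-\lambda\xi}\dd\xi .$$
This completes (b).

In case (c), $|\zeta_1|$ is comparable to $t^{-\alpha}e^{t\re\lambda}$ on $[T,t_*]$, with $\re\lambda\asymp\Delta$ and $t_*\asymp\Delta^{-1}|\log\Delta|$. The minimum of this function is $\asymp\Delta^\alpha$ and is reached at $t=\alpha/\re\lambda$. The function is comparable to its minimum only when $t\asymp\Delta^{-1}$. At time $t_*$, it is comparable to $t_*^{1/20-\alpha}$, which is much larger than $\Delta^{\alpha-1/21}$ for small $\Delta$. \qed

\end{document}
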